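# Separable endomorphisms of Fano varieties

Claude

*Autonomous unpublished manuscript*

This paper establishes the following characterization of projective space, over an algebraically closed field of any characteristic.

**Theorem.** — *A smooth Fano variety of Picard number 1 with a separable endomorphism of degree $>1$ is a projective space.*

In characteristic 0 this is a well-known conjecture. It was proved for homogeneous spaces [PS], hypersurfaces [B], threefolds [A], [ARV], [HM], varieties with linear minimal rational tangents [HN], and the known fourfolds [SZ], [W]. In characteristic $p$, Kawakami and Totaro [KT] treat threefolds, fourfolds of index $>1$ and hypersurfaces when the degree is prime to $p$. They ask whether separability is enough in these cases. The Theorem answers this in every dimension.

We allow wild ramification, so the trace of differential forms, on which [KT] rests, is of no use. Kodaira vanishing and generic smoothness are also unavailable. We use instead a Chern class inequality (Section 1). It is inspired by the argument of [ARV] and [B], which compares Chern numbers through high iterates of the endomorphism. In Section 2 we deduce, for any Picard number, that minimal rational curves sweep out projective spaces with trivial normal bundle. In Section 3 we show that for Picard number 1 such a space fills the variety.

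*Conventions.* Characteristic 0 follows from characteristic $p$ by reduction, since $b_2=1$ and separability persist for a general reduction and $\mathbf P^n$ is rigid. So we work over an uncountable algebraically closed field of characteristic $p>0$. "Very general" means generic over a countable field of definition of the objects already chosen.

We often omit pull-backs from the notation. We write $E^{[e]}$ for the $e$-th Frobenius pull-back of $E$, and $\alpha\le\beta$ if $\beta-\alpha$ is pseudo-effective. If $Q$ is a spanned vector bundle, then $c_i(Q)$ and $c_1(Q)^i-c_i(Q)$, multiplied by nef classes, are non-negative on effective cycles [F, 12.1.7].

## 1. A Chern class inequality

By a *cone* of dimension $m$ we mean a $\mathbf P^1$-bundle $\pi:U\to S$ over a smooth projective variety of dimension $m-1$, with a section $\Sigma$ whose conormal bundle $L$ is ample, such that $A=\Sigma+\pi^*L$ is semi-ample. As $A$ is trivial on $\Sigma$, we have $A^{i+1}=A\cdot L^i$.

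Let $E$ be a vector bundle of rank $n$ on $U$ with $E_{|\Sigma}=E_0\otimes\mathcal O_\Sigma$ trivial. Let $v:\mathcal O(cA)\to E$ be a nonzero map, with $c\ge1$. The saturation of its image is a subbundle at the generic point of $\Sigma$. It therefore defines a rational map $\tau$ from $S$ to the space of lines of $E_0$.

**Proposition 1.** — *Write $n=r+s$. Assume that for every $\varepsilon>0$ there are an alteration $Y\to U$ and a spanned line bundle $M\equiv\eta A$ on $Y$, with $0\le\eta\le\varepsilon$, such that:*

a) *$E\otimes M$ is spanned along the inverse image of $\Sigma$;*

b) *$E\otimes M$ has a generically spanned subbundle $F$ of rank $r$ with $c_1(F)\le\varepsilon A$.*

*Then $\dim\tau(S)<s$.*

*Proof.* Suppose $\dim\tau(S)\ge s$, so that $m>s$. Let $h$ be the hyperplane class on the graph of $\tau$. Then $\kappa=h^sL^{m-1-s}$ is positive.

Fix $\varepsilon$. The hypotheses survive further alterations, so by extracting roots of sections we may assume that $A$ is spanned on $Y$. Let $G\subset E\otimes M$ be the subsheaf generated by the global sections. It contains the image of $\mathcal O(cA)\otimes M$, as well as sections $w_1,\dots,w_r$ generating $F$ generically. It equals $E\otimes M$ over $\Sigma$.

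After blowing up and killing torsion, $G$ is a spanned vector bundle. We may also assume that the saturations in $G$ of the image of $v$ and of $\langle w_1,\dots,w_i\rangle$ are subbundles, which we call $\Lambda$ and $F_i$. We estimate $c_{s+1}(G)A^{m-1-s}$ in two ways.

Put $Q=G/\Lambda$. Since $c_{s+1}(G)=c_{s+1}(Q)+c_1(\Lambda)c_s(Q)$ and $c_1(\Lambda)\ge A$,
$$c_{s+1}(G)A^{m-1-s}\ \ge\ c_s(Q)A^{m-s}\ \ge\ c_s(Q)\cdot\Sigma\cdot L^{m-1-s}\ \ge\ \kappa\,\deg(Y/U).$$
The last inequality holds because $c_s(Q)\equiv h^s$ on each component of the inverse image of $\Sigma$ that dominates $S$.

On the other hand $F_i/F_{i-1}=\mathcal O(\Xi_i)$ with $\Xi_i$ effective, and $\sum\Xi_i\le c_1(F)\le\varepsilon A$. As $G/F_r$ has rank $s$,
$$c_{s+1}(G)=\sum_{i=1}^r\Xi_i\cdot c_s(G/F_i).$$
Since $E$ is trivial on $\Sigma$, we have $c_1(E)\equiv dA$ for some $d$. The bundles $G/F_i$ are spanned, with $c_1\le(d+n\varepsilon)A$. Hence
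$$c_{s+1}(G)A^{m-1-s}\ \le\ r\varepsilon\,(d+n\varepsilon)^s\,(A^m\cdot U)\,\deg(Y/U).$$
The two estimates are incompatible for small $\varepsilon$. ∎

## 2. Minimal rational curves

In this section $X$ is a smooth projective uniruled variety of dimension $n$. We assume that it has a separable endomorphism $f$ with $f^*H\equiv qH$, where $H$ is very ample and $q>1$. Thus $f$ is finite and flat. We fix $a>0$ such that $T_X(aH)$ is spanned, and a very general point $x\in X$.

*Lemma 1.* — *Every rational curve $\mu:\mathbf P^1\to X$ through $x$ is free.*

Suppose that $\mu^*T_X$ has a quotient $\mathcal O(-c)$ with $c\ge1$. Let $C$ be the normalization of a component of $\mathbf P^1\times_{X,f^j}X$. Since $x$ is not a critical value of $f^j$, the differential of $f^j$ gives a nonzero map from $T_{X|C}$ to the pull-back of $\mathcal O(-c)$. Twisting by $aH$ and taking degrees gives $c\le aq^{-j}\deg\mu^*H$. This is false for large $j$. ∎

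Let $\delta$ be the least $H$-degree of a rational curve through $x$. Consider the maps $(\mathbf P^1,0)\to(X,x)$ of degree $\delta$, up to reparametrization. They are free and cannot break, so they form a smooth projective scheme [K, II.2–3]. Let $S$ be one of its components, and $m+1$ the anticanonical degree of its curves. Then $\dim S=m-1$.

The universal curve $U\to S$ has a section $\Sigma$ and an evaluation map $u:U\to X$, with $u^*H=\delta A$. It is a cone. Indeed any curve in $S$ sweeps out a surface, so $L$ is positive on curves. Hence $u$ contracts no curve outside $\Sigma$, and $L$ is ample by Nakai's criterion.

For a free curve $\mu$, let $D_\mu$ be the fibre at $0$ of the sum of the positive summands of $\mu^*T_X$. Its orthogonal consists of the values at $0$ of the sections of $\mu^*\Omega^1_X$. It is also the image of the differential of $\mu\mapsto\mu'(0)$ on the smooth space of free maps sending $0$ to $x$.

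The differential of $u$ gives a map $v:\mathcal O(A)\subset\mathcal O(A+\Sigma)=T_{U/S}\to T_X$, for which $\tau(\mu)=[\mu'(0)]$. Therefore
$$\dim D_\mu\le 1+\dim\tau(S)\qquad\text{for all }\mu\in S.\tag{$*$}$$
We put
$$D_x=\bigcap_{\mu\in S}D_\mu,\qquad s=\dim D_x,\qquad r=n-s.$$
Since $\mu^*T_X$ has a summand of degree $\ge2$, we have $s\le m$.

As Hwang and Mok do [HM], we study the inverse images of these curves. Let $U_j=U\times_{X,f^j}X$, with second projection $u_j$. On $U_j$, the symbols $H$ and $\Omega_X$ denote pull-backs by $u_j$, so that $\delta A\equiv q^jH$. The scheme $U_j$ is reduced and Cohen–Macaulay. It is étale over $U$ along $\Sigma_j=\Sigma\times f^{-j}(x)$.

**Proposition 2.** — *For all large $j$ and some $e$, the bundle $(\Omega_X^r)^{[e]}$ has a section on $U_j$ which is nonzero on every component.*

*Proof.* Take $\mu\in S$ and $\xi\in H^0(\mu^*\Omega^1_X)$. We will find $j$, $e$ and a section of $(\Omega^1_X)^{[e]}$ on $U_j$ whose value on each $\Sigma\times\{x'\}$ is the pull-back of $\xi(0)$ by $f^j$ and Frobenius. Such a section yields one for all larger $j$ and $e$. The covectors $\xi(0)$ span $D_x^\perp$, so a wedge product of $r$ of these sections proves the Proposition.

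We first note a vanishing statement. If $m\ge2$ and $N\equiv cA$ on $U_j$ with $c>0$, then
$$H^0(N^{-t})=H^1(N^{-t})=0\qquad\text{for }t\gg0.$$
This is clear for $H^0$. For $H^1$, choose $t_0$ such that $t_0N-\Sigma_j$ is ample, and put $t'=\lfloor t/t_0\rfloor$. By the Enriques–Severi–Zariski lemma, $H^1(N^{-t}(t'\Sigma_j))=0$ for $t\gg0$. The quotient $N^{-t}(t'\Sigma_j)/N^{-t}$ has no sections, because it is filtered by line bundles on $\Sigma_j$ numerically equivalent to $-iL$, for $1\le i\le t'$. The vanishing follows. It holds equally for the cones over smooth positive-dimensional subvarieties of $S$.

We now construct the section over such subvarieties containing $\mu$, by induction on the dimension, starting from $\xi$ over the point $\mu$. Renaming the subvariety $S$, choose a smooth connected divisor $S'\ni\mu$ with $cS'\equiv c'L$ for positive integers $c,c'$. If $S$ is a curve, take $S'=\{\mu\}$.

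The section already obtained over $S'$ extends by constants to the pull-back of the divisor $\pi^*S'+\Sigma$. After increasing $e$, it is defined on the pull-back $\Delta_j$ of
$$\Delta=c\,\pi^*S'+c'\Sigma\equiv c'A.$$
Dualizing a presentation of $T_X$ gives a sequence
$$0\to\Omega^1_X\to\mathcal O(aH)^{\oplus}\to\mathcal O(a'H)^{\oplus}$$
which stays exact after any pull-back. Keep $e$ fixed, and increase $j$ until $\Delta_j-p^eaH$ and $\Delta_j-p^ea'H$ are numerically positive multiples of $A$.

Pull back once more by a power $t$ of Frobenius, with $t$ a large power of $p$. This gives a section on $t\Delta_j$. By the vanishing of $H^1$, it extends to a section of $\mathcal O(tp^eaH)^\oplus$ on $U_j$. The image of the extension in $\mathcal O(tp^ea'H)^\oplus$ vanishes on $t\Delta_j$, hence everywhere by the vanishing of $H^0$. This is the required section. ∎

These forms live on $U_j$, and we have no trace to bring them down to $U$. However, the normalized class of $u_j(U_j)$ comes back arbitrarily close to that of $u(U)$, and this is enough.

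**Proposition 3.** — *We have $D_\mu=D_x$ for all $\mu\in S$.*

*Proof.* We may assume $m\ge2$. By $(*)$ it suffices to check the hypotheses of Proposition 1 for $E=u^*T_X$.

Fix a large integer $l$. Choose sections $w_1,\dots,w_r$ of $T_X(aH)$ that are very general with respect to $x$ and to the forms of Proposition 2. By the symmetry of algebraic independence, $x$ is then very general with respect to the $w_i$.

Let $\tilde X\to X$ be a modification on which the sections $df^l(w_i)$ generically span a subbundle. Let $g:\tilde X\to X$ be its composite with $f^l$. On $\tilde X$ we write $H$ for $g^*H$. We obtain a spanned line bundle $M\equiv\eta H$, with $\eta=aq^{-l}$, and a generically spanned subbundle $F\subset g^*T_X\otimes M$ of rank $r$. Moreover $g^*T_X\otimes M$ is spanned over $x$, where $f^l$ is étale.

Fix $b>0$, independent of $l$, such that $\Omega^r_X(bH)$ is spanned. Then the class
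$$P=bH-c_1(F\otimes M^{-1})\equiv(b+r\eta)H-c_1(F)$$
is nef.

Form $U_j\times_X\tilde X$ using $u_j$ and $g$. Evaluation of free curves is smooth and $x$ is very general. So the inverse image under $u_j$ of each closed subset of $X$ determined by $g$ has at least the expected codimension. Hence every component $Y$ of this fibre product has dimension $m$ and is generically étale over $U_j$. Put $V=u_*[U]$ and $\gamma=g_*(P^m-b^mH^m)$. The projection formula gives
$$\gamma\cdot(f^j)^*V=\sum_Y\,(P^m-b^mH^m)\cdot Y.$$
For large $j$, the form of Proposition 2 is nonzero on $\det(F\otimes M^{-1})^{[e]}$ over each $Y$, by the choice of the $w_i$. Thus $P\ge bH$ on $Y$. Both classes being nef, we get $\gamma\cdot(f^j)^*V\ge0$ for $j\gg0$.

Consider $\varphi=q^{m-n}f^*$ acting on the real numerical classes of $m$-cycles of $X$. Both $\varphi$ and its inverse $q^{-m}f_*$ preserve effectivity and degree. Effective classes of bounded degree form a bounded set [FL], so $\varphi$ generates a relatively compact group. Hence $\varphi^j$ tends to the identity along a sequence $j\to+\infty$, and $\gamma\cdot V\ge0$.

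Taking $j=0$ in the formula above, we find a component $Y$ of $U\times_X\tilde X$ on which $P^m\ge b^mH^m$. On $Y$ put $\beta=(b+r\eta)H$, and normalize intersection numbers so that $\beta^m=1$. Since $P\le\beta$,
$$\Big(\frac b{b+r\eta}\Big)^m\le P^m\le P^{m-1}\beta\le1.$$
Diskant's inequality for nef and big classes, due to Boucksom, Favre and Jonsson and valid in any characteristic [C], says that $P\ge t\beta$ for
$$t=(P^{m-1}\beta)^{\frac1{m-1}}-\Big((P^{m-1}\beta)^{\frac m{m-1}}-P^m\Big)^{\frac1m}.$$
As $l\to\infty$ we have $\eta\to0$ and $t\to1$. Since $c_1(F)\le(1-t)\beta$ on $Y$, the hypotheses of Proposition 1 hold. ∎

In characteristic $p$ the map $u$ could still be inseparable, which would mean $s<m$. We rule this out by dividing repeatedly by a foliation, as Shen does in [S]. The final count of jets is in the manner of Bogomolov and McQuillan [BM].

**Proposition 4.** — *We have $s=m$.*

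*Proof.* a) Let $U\to\bar U$ be the Stein factorization of $u$; it contracts $\Sigma$ to a vertex. Call a bundle $E$ on $\bar U$ *almost spanned* if the following holds for every $\varepsilon>0$: on some finite cover of $\bar U$ there is a spanned line bundle $M\equiv\eta A$, with $0<\eta\le\varepsilon$, such that $E\otimes M$ is spanned over the vertex.

The covers induced by $f^l$ show that $T_X$ is almost spanned. The property passes to quotients, exterior powers and Frobenius pull-backs. It also passes from $E$ to any extension $0\to\mathcal O^r\to E'\to E\to0$. Indeed $M$ is ample, so $H^1(M)=0$ after composing the cover with a high power of Frobenius.

b) Let $\mathcal H$ be the component of the space of free maps $\mathbf P^1\to X$ that contains the curves of $S$. Evaluation at $0$ factors as $\mathcal H\to W\to X$, where $W\to X$ is étale and $\mathcal H\to W$ is smooth, surjective, with geometrically irreducible generic fibre. The curves of $\mathcal H$ lift to $W$. We view $x$ as the very general point of $W$ whose fibre parametrizes the curves of $S$.

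We construct smooth varieties $W=W_0\to W_1\to\cdots$, each map being finite and purely inseparable of degree $p^s$. At each step we may shrink $W$ and $\mathcal H$, keeping the curves of $S$. We require:

(i) for $\mu\in\mathcal H$, the composite $\mathbf P^1\to W_i$ is $t\mapsto\mu_i(t^{p^i})$, where $\mu_i$ is free, birational onto its image and of anticanonical degree $m+1$; these $\mu_i$ form an open subset $\mathcal H_i$ of $\operatorname{Hom}(\mathbf P^1,W_i)$;

(ii) for $\mu\in S$, the space $D_{\mu_i}$ has dimension $s$ and does not depend on $\mu$;

(iii) $T_{W_i}$ is almost spanned on $\bar U$.

These hold for $i=0$, by Proposition 3 and a). Assume them for $i$, and shrink $\mathcal H_i$ so that $\dim D_{\mu_i}=s$ throughout. By (ii), $D_{\mu_i}$ is constant on the geometric generic fibre of the smooth map $\mathcal H_i\to W_i$. So it descends to a subbundle $D\subset T_{W_i}$ on the image of that map.

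Each curve of $\mathcal H_i$ is tangent to $D$, and on it $D$ is ample while $T_{W_i}/D$ is trivial. Hence the bracket $\Lambda^2D\to T_{W_i}/D$ and the $p$-th power $D^{[1]}\to T_{W_i}/D$ vanish. By [E], the quotient $W_{i+1}=W_i/D$ is smooth, and we have on $W_i$ an exact sequence
$$0\to T_{W_i}/D\to T_{W_{i+1}}\to D^{[1]}\to0.$$

Being tangent to $D$, the curve $\mu_i$ gives a map $t\mapsto\mu_{i+1}(t^p)$ to $W_{i+1}$. The quotient has height one, so $\mu_{i+1}$ is birational onto its image. By the sequence it is free of degree $m+1$. The morphism $\mu_i\mapsto\mu_{i+1}$ is injective between smooth schemes of the same dimension $n+m+1$, hence open. This proves (i).

On $U$ the bundle $T_{W_i}/D$ is trivial on the fibres and on $\Sigma$. So it is $\mathcal O^r$, on $U$ and on $\bar U$. Thus $D$ is a quotient of $\Lambda^{r+1}T_{W_i}$ on $\bar U$, and a) gives (iii).

Now apply Proposition 1 to $E=T_{W_{i+1}}$, with $F=M^{\oplus r}$ and with $v$ given by the differentials of the $\mu_{i+1}$. By (i), the inequality $(*)$ is valid for these curves. We get $\dim D_{\mu_{i+1}}\le s$ for all $\mu\in S$. So $E^*$ has at least $r$ independent sections on each fibre of $U$.

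As the dual of $D^{[1]}$ has no sections on the fibres, $\pi_*E^*\to\mathcal O_S^r$ is an isomorphism. The resulting $r$ global sections of $E^*$ are constant along $\Sigma$, and they cut out $D_{\mu_{i+1}}$. This proves (ii).

c) The fibre of $W\to W_i$ through $x$ has length $p^{is}$. By (i), a section of $\mathcal O_X(NH)$ vanishing on this fibre vanishes to order $p^i$ at $0$ on each curve of $S$. It therefore vanishes on $U$ if $N\delta<p^i$. For such $N$, the map $H^0(X,NH)\to H^0(U,NH)$ has rank at most $p^{is}$. But this rank grows like $N^m$. Letting $i\to\infty$ gives $m\le s$. ∎

**Proposition 5.** — *There are a smooth variety $T$ and an étale morphism $\mathbf P^m\times T\to X$.*

*Proof* (compare [Ar] in characteristic 0). By Propositions 3 and 4, every $\mu\in S$ satisfies
$$\mu^*T_X\cong\mathcal O(2)\oplus\mathcal O(1)^{m-1}\oplus\mathcal O^{r}.$$
So $\tau:S\to\mathbf P(D_x)=\mathbf P^{m-1}$ is everywhere defined and submersive, with $\tau^*\mathcal O(1)=L$. It is finite étale, hence an isomorphism. Since $H^1(\mathbf P^{m-1},\mathcal O(-1))=0$, the cone $U$ is the blow-up of $\mathbf P^m$ at a point. Thus $u$ factors through a map $\nu:\mathbf P^m\to X$.

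The map $\nu$ is an immersion at that point, because the curves of $S$ are immersed. It is an immersion elsewhere, because the sections of $\mu^*T_X$ vanishing at $0$ generate its positive part away from $0$. The sections of the bundles $\mu^*\Omega^1_X$ with given values in $D_x^\perp$ trivialize its conormal bundle.

Hence $H^1(\nu^*T_X)=0$, and $H^0(\nu^*T_X)$ maps onto the $r$-dimensional space of sections of the normal bundle. Take for $T$ a smooth $r$-dimensional subvariety of $\operatorname{Hom}(\mathbf P^m,X)$ through $\nu$ whose tangent space maps onto that space, and shrink it. ∎

## 3. Webs

We now assume that $X$ is Fano of Picard number 1, with a separable endomorphism $f$ of degree $>1$. It is uniruled by Mori's theorem, so Section 2 applies. Moreover $m+1$ is the least anticanonical degree of a rational curve through $x$.

We first make our projective spaces invariant under an iterate of $f$, as in [HN]. The rest of the argument of [HN] depends on tame ramification, and we replace it by a fixed point argument.

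A *web* on $X$ is given by an étale morphism $W\to X$, with $W$ irreducible, and a proper morphism from $W$ with connected fibres of positive dimension. Its *leaves* are the images in $X$ of the general fibres. We identify webs that have the same general leaves.

*Lemma 2.* — *The leaves of a web have dimension $\ge m$. There are finitely many webs with leaves of dimension $m$.*

Let $Z$ be the fibre through a very general point $w\in W$. The class $K_W$ is negative on the curves of $Z$. Apply the bend-and-break theorem of Miyaoka and Mori [K, II.5.8] on a compactification of $W$, with a nef class pulled back from an ample class on the base. It gives a rational curve through $w$ on which that class vanishes, that is, a rational curve in $Z$.

Choose such a curve of least anticanonical degree $d$. It is free by Lemma 1, and $d\ge m+1$. Its deformations through $w$ stay in $Z$ and cannot break. As in Section 2, they sweep out a variety of dimension $d-1$. Thus $\dim Z\ge m$.

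If equality holds, the leaf is the image $u(U)$ of one of the finitely many cones at the image of $w$. Since a web is determined by a leaf through a very general point, the Lemma follows. ∎

By Proposition 5 there is a web with leaves of dimension $m$. Each component of its inverse image under $f$ is again such a web. So by Lemma 2, after replacing $f$ by an iterate, there is one whose leaves are mapped to leaves by $f$. We fix it.

Let $Y\to X$ be the smallest normal Galois cover on which the leaves through a general point can be numbered. Its group $G$ acts faithfully and transitively on the indices; let $G_i$ be the stabilizer of $i$.

Lifting the $i$-th leaf at each point defines a rational fibration $\pi_i:Y\dashrightarrow B_i$. We take $B_i$ projective, with function field algebraically closed in that of $Y$. Let $Z_i(y)$ be the reduced fibre through a general point $y$, so that $gZ_i(y)=Z_{g(i)}(gy)$.

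The étale map $W\to X$ factors through $Y/G_i$. Hence $Y/G_i$ is étale over $X$ on the image of $W$, which is an open union of complete fibres. This gives:

(1) $\pi_i$ is defined and proper near a general fibre;

(2) an element of $G$ that fixes a point of a general fibre of $\pi_i$ belongs to $G_i$;

(3) for $i\ne j$ and $y$ general, $y$ is isolated in $Z_i(y)\cap Z_j(y)$.

Indeed, if (3) failed, $(\pi_i,\pi_j)$ would define on an open subset of $Y/(G_i\cap G_j)$ a web with leaves of dimension $<m$.

Finally, $f$ maps the leaves through a general point bijectively to those through its image. So an iterate of $f$ lifts to a finite separable endomorphism of $Y$ preserving each $\pi_i$. We denote it again by $f$, with $f^*H\equiv qH$. It induces a rational self-map of $B_i$. This map is separable, because the function field of $B_i$ is algebraically closed in that of $Y$.

**Proposition 6.** — *If $g\in G$ maps each general fibre of $\pi_1$ to itself, then $g=1$.*

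*Proof.* Let $i\ne1$. We must show that $g(i)=i$.

a) *We first compare the fibres of $\pi_i$ along a fibre of $\pi_1$.* Let $y\in Y$ be very general. Let $Q_k(y)\subset B_1\times Y$ be the closure of the image of $Z_i(y)$ under $(\pi_1,f^k)$.

The degree of $Z_i(y)\dashrightarrow Q_k(y)$ is non-decreasing in $k$. It is bounded by the degree of $\pi_1$ on $Z_i(y)$, which is finite by (3). After replacing $f$ by an iterate, the finite maps $Q_1(y)\to Q_k(y)$ are therefore birational for all $k\ge1$.

Let $N$ be the normalization of $Q_1(y)$, and $\iota_y:N\to Y$ the second projection. Let $o\in N$ be the point over $(\pi_1(y),f(y))$.

Let $y'\in Z_1(y)$ satisfy $f^k(y')=f^k(y)$; such a point is also very general. Both $Q_k(y)$ and $Q_k(y')$ are components, through $(\pi_1(y),f^k(y))$, of the closure of
$$\{(b,z)\in B_1\times Z_i(f^k(y))\ :\ f^k(b)=\pi_1(z)\}.$$
This set is smooth of dimension $m$ at that point, since $f^k$ is étale at $\pi_1(y)$. Hence $Q_k(y')=Q_k(y)$, and $N$ is also the normalization of $Q_1(y')$. We obtain a morphism $\iota_{y'}:N\to Y$ onto a fibre of $\pi_i$, with
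$$\iota_{y'}(o)=f(y'),\qquad\pi_1\iota_{y'}=\pi_1\iota_y,\qquad f^{k-1}\iota_{y'}=f^{k-1}\iota_y.$$
The last equality gives $\iota_{y'}^*H\equiv\iota_y^*H$. So as $k$ and $y'$ vary, these morphisms stay in a part of $\operatorname{Hom}(N,Y)$ of finite type.

For each $k$ there are $q^{km}$ such points $y'$, because the general fibres of $\pi_1$ all have the same degree. By Bézout's theorem, a fixed proper closed subset of $Z_1(y)$ contains only $O(q^{k(m-1)})$ of them. Thus the points $y'$ are dense in $Z_1(y)$.

In the closure of the set of the $\iota_{y'}$ we can therefore choose an irreducible variety $\mathcal M$ of dimension $m$ such that $\iota\mapsto\iota(o)$ dominates $Z_1(f(y))$. A general $\iota\in\mathcal M$ still satisfies $\pi_1\iota=\pi_1\iota_y$, and maps $N$ onto a general fibre of $\pi_i$. For general $z\in N$, the map $\iota\mapsto\iota(z)$ is generically finite, as it is for $z=o$. So it dominates the fibre of $\pi_1$ over $\pi_1\iota_y(z)$.

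b) *We now look for a fixed point of $g$.* Fix a very general $\iota\in\mathcal M$, and put
$$\Gamma=\{(\iota',z)\in\mathcal M\times N\ :\ \iota'(z)=g\,\iota(z)\}.$$
Since $g$ preserves the general fibres of $\pi_1$, a) shows that some component $\Gamma_0$ of $\Gamma$ dominates $N$, with $\iota'$ general at its general point. In particular $\dim\Gamma_0\ge m$.

Suppose that $\Gamma_0\to\mathcal M$ is not dominant. Then its fibres have positive dimension. So the fibre $g\iota(N)$ of $\pi_{g(i)}$ meets a fibre $\iota'(N)$ of $\pi_i$ in positive dimension at a general point. By (3), $g(i)=i$.

Otherwise $\Gamma_0\to\mathcal M$ is surjective, since it is proper. Then $\Gamma$ contains a point $(\iota,z)$, so $g$ fixes the point $\iota(z)$ of a general fibre of $\pi_i$. By (2), $g(i)=i$ again. ∎

*Proof of the Theorem.* Let $g\in G$ fix a divisor of $Y$ pointwise. The image of this divisor in $X$ is ample, so it meets every leaf. Hence the divisor meets the general fibre of some $\pi_i$. By (2), $g$ belongs to $G_i$. It has a fixed point on each general fibre of $\pi_i$, so it maps that fibre to itself. Proposition 6 gives $g=1$. Thus $Y\to X$ is étale in codimension 1, hence étale by purity.

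As $X$ has Picard number 1 and contains a free rational curve, two general points of $X$ are joined by a free rational curve [K, IV.4.14]. A smooth projective variety with this property is simply connected [S]. Hence $Y=X$.

If $m<n$, then by (1) the closure of the inverse image of a general ample divisor of $B_1$ is a nonzero effective divisor missing a general leaf. This is impossible for Picard number 1. So $m=n$, and Proposition 5 gives an étale morphism $\mathbf P^n\to X$. Its degree divides $\chi(\mathcal O_{\mathbf P^n})=1$. ∎

*Remarks.* — 1) By the Hurwitz formula, a smooth projective variety of Picard number 1 with a ramified separable endomorphism is Fano. So $\mathbf P^n$ is the only such variety.

2) Separability cannot be dropped, as the Frobenius of a variety defined over a finite field shows. Nor is it enough to exclude purely inseparable maps. In characteristic 2 there is a purely inseparable finite map from $\mathbf P^3$ onto a smooth quadric $Q$ [E]. Composing it with a separable projection $Q\to\mathbf P^3$ gives an endomorphism of $Q$ of separable degree 2.
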